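\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\mm}{\mathsf m}
\newcommand{\ww}{\mathbf w}
\newcommand{\N}{\mathrm N}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Vol}{Vol}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
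\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Simultaneous nonvanishing on $\GL_n$]{Simultaneous Nonvanishing of Rankin--Selberg $L$-functions for a Positive Proportion of Cusp Forms on $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix unitary cuspidal representations $\sigma_1,\dots,\sigma_r$ over a number field, of total degree at most $2n-3$, no two of which differ by a power of the norm. We show that the values $L(1/2,\pi\times\sigma_i)$ are simultaneously non-zero for a positive proportion of the cusp forms $\pi$ on $\PGL(n)$, $n\geq3$, in a family of growing level. If the central character may vary, total degree $2n-1$ is allowed. The count is unweighted and the Ramanujan conjecture is not assumed. The off-diagonal terms are controlled by the geometry of numbers.
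\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One expects that any finite list of central values $L(1/2,\pi\times\sigma_i)$ is free of zeros for most cusp forms $\pi$ on $\PGL(n)$, $n\ge3$. Michel, Ramakrishnan and Yang \cite{MRY} proved that, given a Hecke character $\chi$ and a cusp form $\sigma$ on $\GL(2)$, infinitely many $\pi$ on $\PGL(3)$ satisfy $L(1/2,\pi\times\chi)L(1/2,\pi\times\sigma)\neq0$. They ask how many such $\pi$ there are of a given large level, and indicate that a power of the logarithm of the level is within reach. They leave open the case where $\sigma$ is an Eisenstein series. We obtain here a positive proportion, in every rank and for any number of twists, provided their total degree is somewhat less than $2n$.

Several existence results are known in higher rank. Tsuzuki \cite{Ts} treats $n-1$ values of the standard $L$-function on $\PGL(n)/\Q$, and Yang \cite{Y} treats two cuspidal twists of degree $n-1$. Jana and Nunes \cite{JNu} treat two cuspidal twists of degrees $n+1$ and $n-1$ over totally real fields, both unramified and tempered at the finite places. The last two results reach a larger total degree than ours, for twists of these special shapes, but none of the three gives a positive proportion. For $n\geq 3$, the positive proportions known to us concern the standard $L$-function on $\GL(3)/\Q$ alone, and carry harmonic weights (Huang--Liu--Xu \cite{HLX}, Wang--Wang \cite{WW}). Second moments with one cuspidal twist of degree $n$ are studied in \cite{Bl,Jn,DJN}.

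Here is an informal account of the method. To a Dirichlet polynomial $D$ one attaches a Poincar\'e series of level $q$, whose squared norm is the mean square of $D(\pi)$. We do not expand this in Kloosterman sums. Summing first over the mirabolic subgroup gives a function $\phi$ on a space of lattices, and off-diagonal terms occur only at lattices with a vector shorter than $1/q$. So we must show that $|\phi|^2$ has little mass near the cusp. Its integral against the number of dual vectors of length at most $R$ unfolds to the mean square of $D$ over all forms of conductor at most $R$ on the groups $\GL(j)$, $j<n$. The number of lattice points in a ball grows no faster than the volume. Hence the mean square at conductor $R$ is controlled by the mean square at a \emph{smaller} conductor, where the functional equation shortens $D$. Iteration gives the bound we need. We then mollify, and remove the root numbers by averaging over a bounded number of twists.

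For $n=2$, the passage from one level to all smaller moduli on $\GL(1)$ goes back to Iwaniec and Li \cite{IL}, and was used by Chandee and Li \cite{CL}. The self-improving exponent is in the spirit of Heath-Brown \cite{HB}. The use of auxiliary twists against root numbers is inspired by Radziwi\l\l\ and Yang \cite{RY}, and our computation of mollified moments follows the sieve computation in \cite[Appendix D]{GT}. Lemma \ref{arch} is a form of the analytic newvector theory of Jana and Nelson \cite{JNe}. Its proof makes quantitative an enveloping algebra argument used for Kirillov models (cf.\ \cite{Ke}).

We close with the limits of the result. The expected statement, with no bound on the degree, is not proved. Our range is the whole range below the convexity barrier of the families used: at the next degree, a twisted second moment with a power saving would give subconvexity by amplification. Also, our family is not the full Iwahori family of \cite{MRY}. Our forms have conductor exponent one at the large prime, and a fixed amount of auxiliary ramification.

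\section{The Main Result}

Let $F$ be a number field with adele ring $\A$. Call a tuple $(\sigma_1,\dots,\sigma_r)$ of unitary cuspidal automorphic representations of groups $\GL_{d_i}(\A)$ \emph{separated} if $\sigma_i\not\simeq\sigma_{i'}\otimes|\det|^{it}$ for all $i\ne i'$ and $t\in\R$. Its \emph{degree} is $d=\sum d_i$. Distinct representations with central characters trivial on $\R_{>0}$ are always separated.

\begin{thmx}\label{main}
Let $\nu\in\{n-1,n\}$ with $\nu\geq2$, and let $(\sigma_1,\dots,\sigma_r)$ be a separated tuple of degree $d\leq 2\nu-1$. There are an ideal $\mathfrak n$ and a compact set $\Omega$ of spherical unitary representations of $\GL_n(F_\infty)$ with the following property. For every prime ideal $\q$ of sufficiently large norm $q$, there are $\gg q^{\nu}$ unitary cuspidal automorphic representations $\pi$ of $\GL_n(\A)$, of conductor dividing $\mathfrak n\q$ and with $\pi_\infty\in\Omega$, such that
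\[
L(1/2,\pi\times\sigma_1)\cdots L(1/2,\pi\times\sigma_r)\neq0 .
\]
Their central characters are trivial if $\nu=n-1$, and trivial on $\R_{>0}$ if $\nu=n$.
\end{thmx}

\begin{cor}
Let $\chi$ be a unitary Hecke character and $\sigma$ a unitary cuspidal representation of $\GL_2(\A)$. Then $\gg q^2$ cuspidal representations $\pi$ of $\PGL_3(\A)$ as above satisfy $L(1/2,\pi\times\chi)L(1/2,\pi\times\sigma)\ne0$. The same holds for $\sigma=\chi_1\boxplus\chi_2$, if $\chi,\chi_1,\chi_2$ are trivial on $\R_{>0}$.
\end{cor}

\begin{remark}
Up to a constant, $q^\nu$ is the index of the relevant congruence subgroup, and hence the size of the whole family (cf.\ \cite{BM}). We shall find a finite set $\cC$ of characters of order dividing $n$, independent of $\q$, and produce our forms as twists $\pi\otimes\chi$ with $\chi\in\cC$. Here $\pi$ is supercuspidal at one fixed place, has conductor exponent one at $\q$, and is spherical at all other places.
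\end{remark}

\subsection{Notation Guide}

\subsubsection{Number Fields and Measures}
For finite $v$, the symbols $\cO_v,\varpi_v,q_v,\zeta_v$ have their usual meaning. Let $\psi$ be the standard character of $F\bs\A$. We regard $t>0$ as the idele with component $t^{1/[F:\Q]}$ at each Archimedean place and $1$ elsewhere, so that $|t|=t$. In any dimension, $\cB=\prod\cB_v\subset\A^k$ is the product of the unit balls, Euclidean at infinity. At finite places, groups of integral points have volume one. Identities between integrals are understood up to positive constants depending only on $F$ and $n$.

\subsubsection{Reductive Groups}
Put $G_k=\GL_k$, embedded in the upper left corner of $G=G_n$. Let $e_k$ be the $k$-th basis vector, as a row or a column according to context. Let $N_k\subset P_k\subset G_k$ be the upper unipotent subgroup and the subgroup with last row $e_k$. Put $N=N_n$, and extend $\psi$ to $N$ as usual. Let $U_k\subset G$ be the unipotent radical of type $(k,1,\dots,1)$, let $K=\prod K_v$ be the standard maximal compact subgroup, and let $\delta_B$ be the modulus of the Borel subgroup.

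\subsubsection{$L$-functions}
All $L$-functions are finite Euler products, and $C(\cdot)$ is the analytic conductor. For cuspidal $\pi$ put $\mathcal R(\pi)=\operatorname{Res}_{s=1}L(s,\pi\times\tilde\pi)$. We use the standard theory of Rankin--Selberg $L$-functions: continuation, poles, functional equation, convexity, and nonvanishing on $\Re s=1$ \cite{JPSS,JS,MW,Sh}. We also use the following facts about unitary cuspidal representations.
\begin{itemize}
\item At every place their exponents are at most some $\vartheta<1/2$ depending only on the degree \cite{LRS,MS}.
\item $C(\sigma\times\tau)\ll_\sigma C(\tau)^{\deg\sigma}$ \cite{BH}, and $L(1+\eps,\pi\times\tilde\pi)\ll C(\pi)^\eps$ \cite{Li}.
\item Let $a_\sigma(v^k)$ be the $k$-th power sum of the Satake parameters of $\sigma_v$. By Jiang's strong form of Hypothesis H \cite[Theorem 1.3]{Ji}, there is $\delta_0>0$ with
\begin{equation}\label{H}
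\sum_v\sum_{k\ge2}|a_\sigma(v^k)|^2q_v^{-k(1-\delta_0)}<\infty .
\end{equation}
\end{itemize}

\subsubsection{Other Conventions}
We fix a finite set $S$ of places containing the Archimedean places and those where $\psi$ ramifies. Unless stated otherwise, implied constants may depend on $F,n,S,\eps$ and on the fixed representations. They depend polynomially on finitely many derivatives of any smooth weights. The letter $B$ denotes a large exponent.

\section{Test Functions and the Spectral Measure}

\subsection{Dirichlet Polynomials}
Let $\Lambda$ be the tensor product, over $v\notin S$, of copies of the ring of symmetric functions. It has the basis of Schur functions $s_\lambda$, where $\lambda=(\lambda_v)$ is a family of partitions, almost all empty. Put $\N\lambda=\prod q_v^{|\lambda_v|}$. An element $D=\sum D_\lambda s_\lambda$ has a value $D(\tau)$ at an automorphic representation $\tau$, obtained by inserting the inverse roots of $L(s,\tau_v)^{-1}$ for each $v$.

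For cuspidal $\sigma$, let $\alpha_{\sigma,v}$ be the tuple of Satake parameters if $v\notin S$ and $\sigma_v$ is unramified, and zero otherwise. Let $L^\flat(s,\sigma\times\tau)$ be the $L$-function without the Euler factors at the latter places. By Cauchy's identity it equals $\sum_\lambda s_\lambda(\alpha_\sigma)s_\lambda(\tau)\N\lambda^{-s}$. A \emph{block} of length $X\ge1$ for $\sigma$ is an element
\[
\sum_\lambda s_\lambda(\alpha_\sigma)\N\lambda^{-1/2}V(\N\lambda/X)\,s_\lambda\in\Lambda,
\]
with $V$ smooth and supported in $[1/2,2]$. The constant $1$ is a block.

Let $D$ be a product of blocks for $\sigma_1,\dots,\sigma_r$, of lengths $X_i$. For $I\subset\{1,\dots,r\}$ put $X_I=\prod_{i\in I}X_i$ and $d_I=\sum_{i\in I}d_i$, and put $X=\prod_iX_i$. Let $\alpha_v(\mathbf s)$ be the union of the tuples $q_v^{-s_i}\alpha_{\sigma_i,v}$. Mellin inversion gives
\begin{equation}\label{mellin}
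D_\lambda=\int s_\lambda(\alpha(\mathbf s))\N\lambda^{-1/2}\prod_i\widetilde V_i(s_i)X_i^{s_i}\frac{ds_i}{2\pi i}.
\end{equation}
On $\Re s_i=\eps$, the sum $\sum_\lambda|s_\lambda(\alpha(\mathbf s))|^2\N\lambda^{-1}$ is a product of absolutely convergent Rankin--Selberg series. Therefore
\begin{equation}\label{l2}
\sum_\lambda|D_\lambda|^2\N\lambda\ll X^{1+\eps}.
\end{equation}

Put $\mm(\alpha)=\prod_a\max(1,|\alpha_a|)$, $\mm_v=\mm(\alpha_v(\mathbf 0))$ and $\mm(\fb)=\prod_v\mm_v^{\ord_v\fb}$. The next lemma is our substitute for the Ramanujan conjecture.

\begin{lemma}\label{mahler}
The series $\sum_\fb\mm(\fb)^2\N\fb^{-w}$ converges for $w>\max(1,d/2)$.
\end{lemma}
\begin{proof}
We may ignore the places where some $\alpha_{\sigma_i,v}$ is zero, since the geometric series there converge for the reason given next. By unitarity, the parameters are stable under $\alpha\mapsto1/\bar\alpha$. So at most $d/2$ of them lie outside the unit circle, and $\mm_v^2\le q_v^{\vartheta d}$. Also, the elementary symmetric functions $E_l=s_{(1^l)}(\alpha_v(\mathbf 0))$ satisfy $|E_l|=|E_{d-l}|$. Jensen's formula gives $\mm_v\leq\sum_l|E_l|$, whence $\mm_v^2\ll1+\sum_{1\le l\le d/2}|E_l|^2$. Finally, $\sum_v|E_l|^2q_v^{-l(1+\eps)}$ is part of a convergent Rankin--Selberg series.
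\end{proof}

\subsection{Construction of the Whittaker Functions}
Let $v$ be finite with $\psi_v$ unramified. For a partition $\lambda$ with at most $n$ rows, let $W_\lambda$ be the left $(N,\psi_v)$-equivariant, right $K_v$-invariant function supported on $N\varpi_v^\lambda K_v$, with $W_\lambda(\varpi_v^\lambda)=\delta_B^{1/2}(\varpi_v^\lambda)$. These functions are orthonormal on $N\bs G$. For longer partitions put $W_\lambda=0$. We define $W_D$ on $G(\A)$, linearly in $D\in\Lambda$, as follows.
\begin{itemize}
\item At $v\notin S$ we send $s_{\lambda_v}$ to $W_{\lambda_v}$.
\item At finite $v\in S$ we take $W_\emptyset$. If $\psi_v$ is ramified this means $W_\emptyset(t_v\,\cdot)$, where the diagonal matrix $t_v$ conjugates $\psi_v$ to an unramified character.
\item At $v\mid\infty$ we take a fixed non-zero $K_v$-invariant $W_v^\circ\in C_c^\infty(N\bs G,\psi_v)$ which is non-negative on the diagonal torus.
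\end{itemize}

\subsection{The Spectral Measure}
Let $\cX_j$ be the set of ordered sums $\tau=\tau_1\boxplus\dots\boxplus\tau_l$ of unitary cuspidal representations, of total degree $j$. Let $\cX_j(R)$ be the subset where $C(\tau)\le R$. We use the measure
\begin{equation}\label{measure}
d\tau=\prod_a\frac{d\tau_a}{\mathcal R(\tau_a)}\prod_{a<b}|L(1,\tau_a\times\tilde\tau_b)|^{-2},
\end{equation}
where $d\tau_a$ is Lebesgue measure on each line $\{\tau_a\otimes|\det|^{it}\}$.

The $\bar\psi_v$-Whittaker model of $\tau_v$ has the invariant inner product $\int_{N_j\bs P_j}W'\overline{W''}$, taken with right Haar measure \cite{Be,Ba}. Its restriction to $P_j$ contains all of $C_c^\infty(N_j\bs P_j,\bar\psi_v)$ \cite{BZ,Ja,Ke}. For $w\in C_c^\infty(N_j\bs G_j,\psi_v)$, let $\Psi(w)$ be the linear form $W'\mapsto\int_{N_j\bs G_j}wW'$. Put $Q_v(w)=\|\Psi(w)\|^2$ if $v\mid\infty$. If $v$ is finite, multiply this by $L(1,\tau_v\times\tilde\tau_v)/\zeta_v(j)$, which is $\asymp1$. Then, for $w\in C_c^\infty(N_j(\A)\bs G_j(\A),\psi)$,
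\begin{equation}\label{planch}
\int_{G_j(F)\bs G_j(\A)}\Big|\sum_{\gamma\in N_j(F)\bs G_j(F)}w(\gamma h)\Big|^2dh\asymp\int_{\cX_j}\Big(\bigotimes_vQ_v\Big)(w)\,d\tau .
\end{equation}
This is Langlands' spectral decomposition, in which residual data do not contribute because they are not generic \cite{MW}, combined with the formula for the norm of a generic cusp form or Eisenstein series in terms of its Whittaker function. See \cite[\S4]{JNu} and \cite[Appendix A]{FLO}. The only constants suppressed depend on $F$ and the degrees of the $\tau_a$. For $j=0$, the set $\cX_0$ is a point and $Q_v(w)=|w|^2$.

\section{Local Analysis}

Fix a place $v$, an integer $0\le j<n$, and $\tau\in\cX_j$. Let $W$ be a $K_v$-invariant $\psi_v$-Whittaker function on $G(F_v)$. For $a=\diag(1_j,a_{j+1},\dots,a_n)$, a column $y\in F_v^j$ and $h\in G_j(F_v)$, put
\[
w_a(h)=W(ha)|\det h|^{-(n-j)/2},\qquad\psi_y(h)=\psi_v(e_jhy).
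\]
For $c\in F_v^\times$ we shall study the Hermitian form
\[
H_v(W;\tau,c)=\iint_{c\,(y,\,1/a_{j+1})\in\cB_v}Q_v(w_a\psi_y)\,\frac{dy\,da}{\delta_B(a)|\det a|}.
\]

Suppose $j\geq 1$. For a row $\xi\neq0$ choose $h_\xi\in G_j$ with last row $\xi$, and put $f_\xi(p)=(w|\det|^{-1})(ph_\xi)$. Decomposing the Haar measure along $P_j\bs G_j$ gives, up to a constant $\asymp1$,
\begin{equation}\label{fourier}
\Psi(w\psi_y)=\int_{F_v^j}\psi_v(\xi y)\Psi_\xi\,d\xi,\qquad\Psi_\xi(W')=\int_{N_j\bs P_j}f_\xi(p)W'(ph_\xi)\,dp .
\end{equation}
Here $\|\Psi_\xi\|=\|f_\xi\|_2$. In particular $Q_v(w)\ll_w1$, uniformly in $\tau$. Plancherel's formula in $y$ gives
\begin{equation}\label{pars}
\int_{F_v^j}Q_v(w\psi_y)\,dy\asymp\int_{N_j\bs G_j}\frac{|w|^2}{|\det|},\qquad\text{whence}\qquad H_v(W;\tau,c)\ll\int_{N\bs G}\frac{|W|^2}{|\det|}.
\end{equation}
The constants are uniform in $v$ and $\tau$, and \eqref{pars} is trivial for $j=0$.

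\subsection{Archimedean Places}

\begin{lemma}\label{arch}
Let $v\mid\infty$. Then $H_v(W_v^\circ;\tau,c)$ vanishes unless $|c|_v\ll1$, and it is $\ll_B(1+|c|_vC(\tau_v))^{-B}$. It is $\gg1$ if $|c|_vC(\tau_v)$ is sufficiently small.
\end{lemma}
\begin{proof}
The variable $a$ stays in a compact set. This gives the first assertion and settles $j=0$. Let $j\ge1$, and suppose first that $v$ is real. Put $L_{ab}f(h)=\frac d{dt}f(e^{-tE_{ab}}h)|_{t=0}$ and $\mathcal E_{ab}=L_{ab}+\delta_{ab}(u-b+1)$. Consider the Capelli determinants
\[
z_k(u)=\sum_{s\in\mathfrak S_k}\operatorname{sgn}(s)\,\mathcal E_{s(1)1}\cdots\mathcal E_{s(k)k},\qquad z_0=1 .
\]
The coefficients of $z_j(u)$ are bi-invariant operators on $G_j$. On the Whittaker model of $\tau_v$, the operator $z_j(u)$ is a monic polynomial $\chi_\tau(u)$, whose roots are the entries of the infinitesimal character up to sign and a bounded shift. The largest coefficient of a polynomial is comparable to its Mahler measure. So the largest coefficient $\mathsf C$ of $\chi_\tau$ is $\asymp C(\tau_v)$, and likewise for $\tilde\tau$.

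\emph{Upper bound.} Conjugation by $\psi_y$ fixes $L_{ab}$ if $a<j$, and adds to $L_{jb}$ a multiple of the function $e_bhy$. Each monomial of $z_j(u)$ has exactly one factor from the last row. So for every coefficient $z$ of $z_j(u)$,
\[
z^B(w\psi_y)=\sum_{|\beta|\le B}y^\beta w_\beta\psi_y,\qquad w_\beta\in C_c^\infty(N_j\bs G_j,\psi_v).
\]
Integrating by parts gives $\mathsf C^B\|\Psi(w\psi_y)\|\ll(1+\|y\|)^B\sum_\beta\|\Psi(w_\beta\psi_y)\|$. In the domain of integration $1+\|y\|\ll1/\|c\|$, and we conclude by \eqref{pars}.

\emph{Lower bound.} We claim that for $f$ in a bounded subset of $C_c^\infty(N_j\bs P_j,\bar\psi_v)$, regarded as a vector of $\tau_v$, and for fixed $Y\in\mathfrak{gl}_j$,
\begin{equation}\label{deriv}
\|\tau_v(Y)f\|\ll\mathsf C .
\end{equation}
Let $W'$ be the Whittaker function extending $f$. For $a<b$ we have $L_{ab}W'=c_0\delta_{b,a+1}W'$, with a constant $c_0\neq0$. Consider a monomial of $z_j(u)W'$ with $s(b)=j$. Reading from the right, it vanishes unless $s(a)=a-1$ for all $a>b$. Hence
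\[
\chi_\tau(u)W'=\sum_{b=1}^j(-c_0)^{j-b}z_{b-1}(u)\,\mathcal E_{jb}W' .
\]
The operator $z_{b-1}(u)$ is monic of degree $b-1$ in $u$, and is tangent to $P_j$. Restrict to $P_j$ and compare the coefficients of $u^{j-1},\dots,u^0$ in turn. This expresses $L_{jj}W',\dots,L_{j1}W'$ on $P_j$ as combinations of fixed differential operators applied to $f$, with coefficients $O(\mathsf C)$. The remaining $L_{ab}$ are tangent to $P_j$. On compact sets, right derivatives are bounded combinations of left derivatives, so \eqref{deriv} follows.

The form $\Psi_\xi$ in \eqref{fourier} is the pairing with $\tau_v(h_\xi)^{-1}\bar f_\xi$. It is compactly supported in $\xi\ne0$, and $h_\xi$ may be chosen smoothly near any point. By \eqref{deriv}, $\|\nabla_\xi\Psi_\xi\|\ll\mathsf C$, so that $\int\|y\|^2Q_v(w_a\psi_y)\,dy\ll\mathsf C^2$. Thus the range $\|y\|>1/(2\|c\|)$ contributes $O(\|c\|^2\mathsf C^2)$ to the integral over all $y$ and $a$. The full integral is $\asymp1$ by \eqref{pars}, which proves the lower bound.

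If $v$ is complex, the complexified Lie algebra is a sum of two copies of $\mathfrak{gl}_j$. We apply the same argument to each copy, now with $\mathsf C^2\asymp C(\tau_v)$ and $\|c\|^2=|c|_v$.
\end{proof}

\subsection{Non-Archimedean Places}
Let $\psi_v$ be unramified. Let $e_\tau$ be the conductor exponent of $\tau_v$, let $\beta$ be the inverse roots of $L(s,\tau_v)^{-1}$, and put $b=\ord_v(c)-e_\tau$. Write $H_v(W;\tau,c)=\|\iota W\|^2$, where $\iota W$ is the vector-valued function $(y,a)\mapsto\Psi(w_a\psi_y)$ in the evident Hilbert space. For $\alpha$ in the open unit polydisc of $\mathbb C^d$, put
\[
W^\alpha=\sum_\lambda s_\lambda(\alpha)q_v^{-|\lambda|/2}W_\lambda,\qquad L(\alpha)=\prod_{a,a'}(1-\alpha_a\beta_{a'}q_v^{-1/2})^{-1}.
\]
By \eqref{pars}, $\iota W^\alpha$ is defined and holomorphic in $\alpha$.

\begin{lemma}\label{nonarch}
\textup{(i)} If $b\geq0$, then $H_v(\sum D_\lambda W_\lambda;\tau,c)\gg|\sum D_\lambda s_\lambda(\beta)|^2$. The two sides are equal if $\ord_v(c)=e_\tau=0$.

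\textup{(ii)} We have $\iota W^\alpha=L(\alpha)p(\alpha)$ with a vector-valued polynomial $p$, which is zero if $b<0$. If $b\geq0$, then for all $\alpha\in\mathbb C^d$,
\[
\|p(\alpha)\|^2\ll(b+1)^{d^2}\mm(\alpha)^{2b}.
\]
If $\ord_v(c)=e_\tau=0$, then $p$ is a constant unit vector.

The implied constants depend only on $n$ and $d$.
\end{lemma}
\begin{proof}
(i) Keep only $|a_{j+1}|=\dots=|a_n|=1$ and $y\in\varpi_v^{-e_\tau}\cO_v^j$. Nothing is lost if $\ord_v(c)=e_\tau=0$. Then $w=w_a$ is the analogue on $G_j$ of $\sum D_\lambda W_\lambda$. If $e_\tau=0$, then $\psi_y=1$ on its support, and the claim is the Shintani formula.

Let $e_\tau>0$. For $\xi$ modulo $\varpi_v^{e_\tau}$, let $w^\xi$ be the restriction of $w$ to the set $e_jh\equiv\xi$. The $y$-integral equals $q_v^{je_\tau}\sum_\xi Q_v(w^\xi)$. The $\asymp q_v^{je_\tau}$ primitive $\xi$ all contribute equally. The newvector $W'$ of $\tau_v$ satisfies $W'(\varpi_v^\lambda)=\delta_B^{1/2}(\varpi_v^\lambda)s_\lambda(\beta)$ when $\lambda_j=0$, with the modulus of $G_j$ \cite{Ma,Mi}. Its squared norm is $\sum|s_\lambda(\beta)|^2q_v^{-|\lambda|}\ll1$. As $\beta$ has fewer than $j$ entries, $\int w^{e_j}W'$ equals $\sum D_\lambda s_\lambda(\beta)$ times a volume $\asymp q_v^{-je_\tau}$. This proves (i).

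(ii) Put $p=\iota W^\alpha/L(\alpha)$. We show that this power series has degree at most $b$ in each variable. For $j=0$ this is clear, since only partitions with $\lambda_1\le b$ are seen. Let $j\geq1$. By adding variables, later set to zero, we may suppose that $\alpha$ has $m>n$ entries. Let $\Pi_\alpha$ be the unramified principal series of $\GL_m(F_v)$ with parameter $\alpha$, and $\mathbb W_\alpha$ its normalized spherical Whittaker function. Then $W^\alpha=|\det|^{-(m-n-1)/2}\mathbb W_\alpha$ on $G$.

Fix $(y,a)$ in the domain of integration. Put $g=u(y)a$, where $u(y)$ is the unipotent matrix with $y$ in column $j+1$. Then $\Psi(w_a\psi_y)(W')$ is a constant multiple of the zeta integral of $\mathbb W_\alpha(\cdot\,g)$ and $W'$ at $s=1/2$. We use the local functional equation \cite[Theorem 2.7]{JPSS}, which gives an identity between the homogeneous components in $\alpha$ of its two sides. The epsilon factor of $\Pi_\alpha\times\tau_v$ is a constant times $(\prod\alpha_a)^{e_\tau}$. The inverse of the dual $L$-factor is a polynomial in the $\alpha_a^{-1}$. The dual integral involves the spherical Whittaker function with parameter $\alpha^{-1}$, at the matrices
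\[
\begin{pmatrix}h&&\\x&1_{m-j-1}&\\&&1\end{pmatrix}\begin{pmatrix}1_j&\\&w_{m-j}\end{pmatrix}{}^tg^{-1},
\]
where $w_{m-j}$ is the long Weyl element. The last row of such a matrix is the transpose of $g^{-1}e_{j+1}=(-y,1/a_{j+1},0,\dots,0)$, so it lies in $c^{-1}\cO_v^m$. By the Shintani formula, the value there lies in $(\prod\alpha_a)^{\ord_v(c)}\mathbb C[\alpha_1^{-1},\dots,\alpha_m^{-1}]$. Hence every monomial of $p$ has degree at most $b$ in each variable, as claimed.

Now let $b\geq0$ and $\varrho=1-1/(b+2)$. On the torus $|\alpha_a|=\varrho$ we have $L(\alpha)^{-1}\ll1$. By \eqref{pars}, on this torus
\[
\|p(\alpha)\|^2\ll\sum_\lambda|s_\lambda(\alpha)|^2\le(1-\varrho^2)^{-d^2}.
\]
The maximum principle, applied in each variable inside and outside the circle, bounds $\|p(\alpha)\|$ everywhere by $\prod_a\max(1,|\alpha_a|/\varrho)^b$ times its maximum on the torus. Since $\varrho^{-b}\ll1$, the estimate follows. The last assertion follows from the degree bound and (i).
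\end{proof}

If $\psi_v$ is ramified, the substitution $g\mapsto t_vg$ reduces us to the lemma. It changes constants, and shifts $\ord_v(c)$ by a fixed integer.

\section{The Mass Near the Cusp}

\subsection{Counting Lattice Points}
For $h\in G_k(\A)$ and $t>0$, put $\cN(h,t)=\#\{\xi\in F^k:\xi h\in t\cB\}$. This counts the points of a Euclidean lattice of rank $k[F:\Q]$ in a ball of radius $t^{1/[F:\Q]}$. It is therefore $\asymp\prod_l\max(1,t^{1/[F:\Q]}/m_l)$, where the $m_l$ are the successive minima. For $t\le t'$ it follows that
\begin{align}
\cN(h,t')&\ll(t'/t)^k\,\cN(h,t),\label{double}\\
\cN(h,t)&\ll(t/t')^{1/[F:\Q]}\,\cN(h,t')\qquad\text{if }\cN(h,t)>1.\label{grow}
\end{align}
The norm one idele class group is compact. So for a compact $\mathcal K\subset\A^k$ there is $C$ such that, for every idele $z$, the set $z\mathcal K$ lies in an $F^\times$-multiple of $C|z|\cB$. Applying this to $\mathcal K-\mathcal K$, we see that any translate of $z\mathcal K$ contains at most $\cN(h,C|z|)$ points $\xi h$. Poisson summation, for a majorant of $\mathbf 1_\cB$ with compactly supported Fourier transform, now gives
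\begin{equation}\label{poisson}
\cN(h,1/R)\ll R^{-k}|\det h|^{-1}\cN({}^th^{-1},R).
\end{equation}

\subsection{Unfolding}
For $1\le k\le n$, $g\in G(\A)$ and $R\geq1$, define
\[
\phi_k(g)=\sum_{\gamma\in N_k(F)\bs P_k(F)}W_D(\gamma g),\qquad\theta_k(g,R)=\#\{x\in F^k:g^{-1}x\in R\cB\},
\]
where $F^k$ is the span of the columns $e_1,\dots,e_k$. Put
\[
T_k(R)=\int_{P_k(F)U_k(\A)\bs G(\A)}|\phi_k(g)|^2\theta_k(g,R)\frac{dg}{|\det g|},\qquad T_0=\int_{N(\A)\bs G(\A)}\frac{|W_D|^2}{|\det|}.
\]
The integrands have compact support. By \eqref{double},
\begin{equation}\label{mono}
T_k(R)\ll(R/R')^k\,T_k(R')\qquad(1\le R'\le R).
\end{equation}

\begin{lemma}\label{unfold}
With $H=\bigotimes_vH_v$, we have
\begin{equation}\label{spec}
T_k(R)\asymp T_0+\sum_{j<k}\int_{\cX_j}\sum_{c\in F^\times}H(W_D;\tau,c/R)\,d\tau .
\end{equation}
Consequently, for $j<k$,
\begin{equation}\label{lower}
\int_{\cX_j(R)}|D(\tau)|^2d\tau\ll R^\eps\,T_k(R).
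\end{equation}
\end{lemma}
\begin{proof}
Put $j=k-1$, and split $\theta_k$ according to the last coordinate $c$ of $x$. The terms with $c=0$ give $\theta_j$, which is left invariant under $G_j(F)U_j(\A)$. For $j\ge1$, the identity $\phi_k(g)=\sum_{P_j(F)\bs G_j(F)}\phi_j(\gamma g)$ is the Fourier expansion of $\phi_k$ along column $k$. By Parseval's formula these terms contribute $T_j(R)$. For $j=0$ they contribute $T_0$.

For each $c\ne0$, the vectors $x$ form a single $P_k(F)$-orbit, and the stabilizer of $ce_k$ is $G_j(F)$. We unfold, and write $g=h\,u(y)\,a\,\mathbf k$ modulo $U_k(\A)$, with $h\in G_j(\A)$ and $\mathbf k\in K$. In these coordinates
\[
\frac{dg}{|\det g|}=\frac{dh}{|\det h|^{n-j}}\,\frac{dy\,da\,d\mathbf k}{\delta_B(a)|\det a|}.
\]
The condition $cg^{-1}e_k\in R\cB$ becomes $(c/R)(y,1/a_k)\in\cB$. Apply \eqref{planch} to the integral over $h$. This gives the $j$-th term of \eqref{spec}, and \eqref{spec} follows by induction on $k$.

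Let $\tau\in\cX_j(R)$, and let $C$ be a large constant. By Minkowski's theorem there is $c\in F^\times$ such that $b\geq0$ at every finite place and $|c/(CR)|_vC(\tau_v)$ is small at every Archimedean place. Inequalities between positive semi-definite forms are preserved by tensor products. So Lemmas \ref{arch} and \ref{nonarch}(i) give $H(W_D;\tau,c/(CR))\gg R^{-\eps}|D(\tau)|^2$, where a constant is lost at each prime dividing $c$. Since $T_k(CR)\ll T_k(R)$, we obtain \eqref{lower}.
\end{proof}

\subsection{The Iteration}
We need an approximate functional equation that is insensitive to non-tempered local components.

\begin{lemma}\label{afe}
Let $\sigma$ be cuspidal, $\tau\in\cX_j(R)$ and $|t|\le R^\eps$. Then
\[
L^\flat(\tfrac12+it,\sigma\times\tau)\ll1+R^{O(\eps)}\sum_X\int_{|u|\le2R^\eps}|A_{X,u}(\tau)|\,du .
\]
Here $X$ runs over the powers of $2$ up to $R^{\deg\sigma/2+O(\eps)}$, and $A_{X,u}$ is the block for $\sigma$ of length $X$ and weight $V(x)x^{-2\eps-iu}$, where $V$ generates a fixed dyadic partition of unity.
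\end{lemma}
\begin{proof}
Write $\mathcal L(s)=L^\flat(\frac12+it+s,\sigma\times\tau)=\gamma(s)\overline{\mathcal L(-\bar s)}$. Its analytic conductor $C$ is $\ll R^{\deg\sigma+O(\eps)}$. Let $Y(s)$ be the product of the following $O(1)$ factors:
\begin{itemize}
\item $L_v(\frac12-it-s,\tilde\sigma\times\tilde\tau)^{-1}$, for each omitted finite place $v$;
\item $(s-s_0)/(1+|s_0|)$, for each pole $s_0$ of $\mathcal L$ and each pole with $\Re s_0\le1$ of $L_\infty(\frac12-it-s,\tilde\sigma\times\tilde\tau)$, with multiplicity.
\end{itemize}
Then $|Y|\gg_\eps1$ on some circle about $0$ of radius in $[\eps/2,\eps]$. By the maximum principle it suffices to bound $(Y\mathcal L)(s_1)$ for $s_1$ on that circle.

The function $Y\mathcal L$ is entire. By Stirling's formula, $Y(s)\gamma(s)\ll(1+|s|)^{O_B(1)}C^{-\Re s}$ for $-B\le\Re s\le0$. Express $(Y\mathcal L)(s_1)$ as the difference of the integrals of
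\[
(Y\mathcal L)(s)\,C^{(s-s_1)/2}e^{(s-s_1)^2}/(s-s_1)
\]
over $\Re s=\pm B$. Apply the functional equation on the left line, expand both Dirichlet series, and insert the partition of unity. For large $B$, the blocks of length greater than $C^{1/2}R^\eps$ contribute $O(1)$. For the others, move the contours to $\Re s=\pm2\eps$ and truncate at height $R^\eps$.
\end{proof}

\begin{prop}\label{mass}
Let $(\sigma_1,\dots,\sigma_r)$ be separated, of any degree $d$, and let $1\le k\le n$. Put $\kappa_I=\max(k-d_I,(d-d_I)/2)$. For $j<k$ and $t\in\R^r$,
\begin{equation}\label{moment}
\int_{\cX_j(R)}\prod_i|L^\flat(\tfrac12+it_i,\sigma_i\times\tau)|^2d\tau\ll R^{\kappa_\emptyset+\eps}(1+\|t\|)^{O_\eps(1)} .
\end{equation}
If $D$ is a product of blocks for the $\sigma_i$, then
\begin{equation}\label{Tbound}
T_k(R)\ll X^{1+\eps}+\sum_{I:\ d_I<k}X_IR^{\kappa_I+\eps}.
\end{equation}
\end{prop}
\begin{proof}
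We use induction on $r$. For $r=0$ we have $D=1$, and both claims follow from \eqref{mono} with $R'=1$ and \eqref{lower}. Let $r\geq1$. Call $\kappa\ge\kappa_\emptyset$ \emph{admissible} if \eqref{moment} holds for all $j<k$ with $\kappa$ in place of $\kappa_\emptyset$. By convexity and the case $r=0$, some $\kappa$ is admissible.

\emph{Step 1: if $\kappa$ is admissible, then \eqref{Tbound} holds with $\kappa$ in place of $\kappa_\emptyset$.} In this step we write $\kappa_\emptyset$ for $\kappa$. We estimate the right side of \eqref{spec}. By \eqref{l2}, $T_0\ll X^{1+\eps}$. Given $\tau$ and $c$, let $\fb$ be the fractional ideal whose exponents are the integers $b$ of Lemma \ref{nonarch}. Only integral $\fb$ contribute, and only those $c$ with $|c/R|_v\ll1$ for all $v\mid\infty$. So $\N\fb\ll R$, and each $\fb$ arises from $O(R^\eps)$ elements $c$. By Lemma \ref{arch}, the Archimedean factor is $\ll(1+C(\tau)\N\fb/R)^{-B}$.

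By \eqref{mellin} and Lemma \ref{nonarch}(ii), the factor at the finite places is the squared norm of
\[
\int\bigotimes_vp_v(\alpha_v(\mathbf s))\prod_iL^\flat(\tfrac12+s_i,\sigma_i\times\tau)\widetilde V_i(s_i)X_i^{s_i}\frac{ds_i}{2\pi i},
\]
with all $\Re s_i$ large. Move every contour to $\Re s_i=0$. We meet a pole at $s_i=\frac12+iu_i$ when $\tau_i'=\tilde\sigma_i\otimes|\det|^{-iu_i}$ is a constituent of $\tau$. For almost all $\tau$ these poles are simple. We obtain $O(1)$ terms, in each of which residues are taken for $i$ in some set $I$. Since the tuple is separated, different $i\in I$ use different constituents. Thus, up to order,
\[
\tau=\tau'\boxplus\big(\boxplus_{i\in I}\tau_i'\big),\qquad\tau'\in\cX_{j-d_I},\qquad C(\tau')\le C(\tau).
\]
For $i\in I$ the parameters $q_v^{-s_i}\alpha_{\sigma_i,v}$ lie in the unit disc. Hence $\|\bigotimes p_v\|^2\ll R^\eps\mm'(\fb)^2$, where $\mm'$ is formed from the $\sigma_i$ with $i\notin I$.

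The residue in $s_i$ contains the factor $L^\flat(1+iu_i,\sigma_i\times\tau')\ll|L(1+iu_i,\sigma_i\times\tau')|$. The square of the latter cancels against the measure \eqref{measure}. The factors $L^\flat(\cdot,\sigma_{i'}\times\tau_i')$ with $i'\ne i$ are entire and of polynomial growth in the imaginary parts. Those with $i,i'\in I$ also cancel the remaining denominators of \eqref{measure} which involve the $\tau'_i$. The $\widetilde V_i$ decay rapidly. By Cauchy--Schwarz, the contribution of this term to \eqref{spec} is therefore
\begin{multline*}
\ll R^\eps X_I\sum_{\N\fb\ll R}\mm'(\fb)^2\iint\Big(1+\frac{C(\tau')\N\fb}R\Big)^{-B}\\
\times\prod_{i\notin I}|L^\flat(\tfrac12+it_i,\sigma_i\times\tau')|^2\frac{d\tau'\,dt}{(1+\|t\|)^{B}} .
\end{multline*}
The double integral is $\ll(R/\N\fb)^{\kappa_I+\eps}$. For $I=\emptyset$ this is admissibility, and for $I\neq\emptyset$ it is the induction hypothesis with $k-d_I$ in place of $k$. Since $\kappa_I\ge\max(1,(d-d_I)/2)$, the sum over $\fb$ converges by Lemma \ref{mahler}. This completes Step 1.

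\emph{Step 2: if $\kappa$ is admissible, then so is $\kappa'=\kappa_\emptyset(2-\kappa_\emptyset/\kappa)$.} Let $\eps_1$ be small in terms of $\eps$. For $\|t\|>R^{\eps_1}$ there is nothing to prove, since we may enlarge the power of $1+\|t\|$. Otherwise apply Lemma \ref{afe}, with $\eps_1$, to each factor, and then apply \eqref{lower}. We are reduced to bounding $T_k(R)$ when $X_i\le R^{d_i/2+O(\eps_1)}$ and the weights have $l$-th derivatives $O_l(R^{l\eps_1})$. Put $R'=R^{\kappa_\emptyset/\kappa}$. Since $d_I/2+\kappa_I\le\kappa_\emptyset$ and $d/2\le\kappa_\emptyset$, Step 1 gives $T_k(R')\ll R^{\kappa_\emptyset+O(\eps)}$. As $k\le\kappa_\emptyset$, \eqref{mono} now gives $T_k(R)\ll R^{\kappa'+O(\eps)}$. This completes Step 2.

We have $\kappa'\geq\kappa_\emptyset$ and $\kappa-\kappa'=(\kappa-\kappa_\emptyset)^2/\kappa$. So the iterates decrease to $\kappa_\emptyset$, which is therefore admissible. Step 1 then gives \eqref{Tbound}.
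\end{proof}

\section{The Two Sides of the Orthogonality Relation}

\subsection{The Family}
Let $\nu$ be as in Theorem \ref{main}. Put $Z'=\A^\times$ if $\nu=n-1$, and $Z'=\R_{>0}$ if $\nu=n$. Let $[Z']$ be its image in $F^\times\bs\A^\times$. Fix a finite place $v_0\in S$ where $\psi$ is unramified, and a supercuspidal representation $\rho$ of $\PGL_n(F_{v_0})$. For a prime $\q\notin S$, let $\cF_\q$ be the set of unitary cuspidal $\pi$ on $G$ such that
\begin{itemize}
\item the central character is trivial on $Z'$;
\item $\pi_{v_0}$ is an unramified twist of $\rho$;
\item $\pi_\q$ has conductor exponent one, and $\pi$ is spherical at all other places.
\end{itemize}

Let $g_v$, $v\notin S$, be independent Haar random matrices. We take $g_\q\in\mathrm U(n-1)$. For $v\ne\q$ we take $g_v\in\mathrm{SU}(n)$ if $\nu=n-1$, and $g_v\in\mathrm U(n)$ if $\nu=n$. Evaluation at the eigenvalues of the $g_v$ makes each $D\in\Lambda$ a random variable. We write $\E$ for the expectation.

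\begin{prop}\label{orth}
There are $\eta,\delta>0$ depending only on $n$ and $F$, and weights $0\le\ww(\pi)\ll q^{-\nu}\mathcal R(\pi)^{-1}$, with the following property. Let $D$ be the product of some $s_\mu$ with $\N\mu\le q^\eta$ and of blocks of lengths $X_i\le q^{d_i/2+\eta}$ for a separated tuple of degree at most $2\nu-1$. Let $D'$ be of the same form, possibly for another tuple. Then
\[
\sum_{\pi\in\cF_\q}\ww(\pi)D(\pi)\overline{D'(\pi)}=\E[D\overline{D'}]+O(q^{-\delta}).
\]
\end{prop}

The proof occupies the next three subsections. Let $W^\rho$ be the newvector in the $\psi_{v_0}$-Whittaker model of $\tilde\rho$, restricted to $|\det|=1$. It has compact support modulo $N$. Define $W_D^\sharp$ by replacing the $v_0$-component of $W_D$ with $W^\rho$, and multiplying by the characteristic function of $e_ng_\q\equiv e_n\bmod\q$. Put
\[
f(g)=\sum_{\gamma\in N(F)\bs P_n(F)}W_D^\sharp(\gamma g),\qquad\cP f(g)=\int_{[Z']}\sum_{\gamma\in P_n(F)\bs G(F)}f(\gamma zg)\,dz,
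\]
and define $f'$ likewise from $D'$. The inner product on $Z'G(F)\bs G(\A)$ is
\begin{equation}\label{geom}
\langle\cP f,\cP f'\rangle=\int_{[Z']}\int_{P_n(F)\bs G(\A)}f(g)\sum_{\gamma\in P_n(F)\bs G(F)}\overline{f'(\gamma zg)}\,dg\,dz .
\end{equation}
The cosets $\gamma$ correspond to the non-zero rows $\xi=e_n\gamma$. Let $\xi^*\in F^\nu$ consist of the first $\nu$ coordinates of $\xi-e_n$. We call $\gamma$ \emph{diagonal} if $\xi^*=0$.

\subsection{The Diagonal Term}
The diagonal cosets are those of $Z'\cap F^\times$. By Parseval's formula, as in Lemma \ref{unfold}, they contribute
\[
\int_{Z'}\int_{N(\A)\bs G(\A)}W_D^\sharp(g)\overline{W_{D'}^\sharp(zg)}\,dg\,dz=\mathcal V\,\E[D\overline{D'}],\qquad\mathcal V\asymp q^{\nu-2n}.
\]
Indeed, at $v\notin S\cup\{\q\}$ the $W_\lambda$ are orthonormal, like the characters $s_\lambda$ of $\mathrm U(n)$. If $\nu=n-1$, integration over the centre identifies partitions which differ by full columns, as on $\mathrm{SU}(n)$. At $\q$ only partitions with $\lambda_n=0$ survive, as on $\mathrm U(n-1)$, with the factor $(q^n-1)^{-1}(q-1)^{\nu-n}$. The places in $S$ give a positive constant.

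\subsection{The Off-diagonal Terms}
Put $R=q^{1-1/(4n)}$. We first show that
\begin{equation}\label{fmass}
\int_{P_n(F)\bs G(\A)}|f(g)|^2\theta_\nu(g,R)\frac{dg}{|\det g|}\ll q^{-n+O(\eta)}R^\nu .
\end{equation}
Let $\phi_n$ be attached to the product of blocks alone. With $\phi_n$ in place of $f$, the integral equals $T_\nu(R)$; for $\nu=n-1$ this was shown in the proof of Lemma \ref{unfold}. In \eqref{Tbound} the term $I=\emptyset$ is $R^{\nu+\eps}$. All other terms are $\ll q^{\nu-1/2+O(\eta)}$, since $d\le2\nu-1$, whereas $R^\nu\ge q^{\nu-1/4}$. So $T_\nu(R)\ll R^\nu q^{O(\eta)}$. We pass from $\phi_n$ to $f$ in three steps.
\begin{itemize}
\item By the Shintani formula, multiplication by $s_\mu$ replaces $\phi_n$ with $\int\varphi(x)\phi_n(\cdot\,x^{-1})\,dx$, where $\varphi$ is the Hecke function with Satake transform $s_\mu$. We have $\|\varphi\|_1\le\N\mu^{O(1)}$. On the support of $\varphi$, the matrix $x$ is integral and $|\det x|^{-1}=\N\mu$. Since $\theta_\nu(gx,R)\le\theta_\nu(g,R)$, this costs $q^{O(\eta)}$.
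\item The space $C_c^\infty(N\bs G(F_{v_0}),\psi_{v_0})$ is an irreducible representation of $P_{n+1}(F_{v_0})$ \cite[\S5]{BZ}. So $W^\rho$ is a finite combination of functions $\psi_{v_0}(e_ngy)W_\emptyset(gx)$. The first factor is left $P_n$-invariant and has modulus one. The translation by $x$ costs a constant, by \eqref{double}.
\item The congruence at $\q$ gains $q^{-n}$, as the rest of the integrand is right $K_\q$-invariant.
\end{itemize}
This proves \eqref{fmass}.

If $\nu=n$ put $h=g$. If $\nu=n-1$, write $g=u\diag(h,a_n)\mathbf k$ with $u\in U_{n-1}(\A)$, $h\in G_{n-1}(\A)$ and $\mathbf k\in K$. In both cases put $\mathcal M(g,t)=\cN(h,t)|\det h|/|\det g|$. Since $\theta_\nu(g,R)=\cN({}^th^{-1},R)$, \eqref{poisson} and \eqref{fmass} give
\begin{equation}\label{Mmass}
\int|f(g)|^2\mathcal M(g,1/R)\,dg\ll q^{-n+O(\eta)}.
\end{equation}

On the supports of $f$ and $f'$, the row $e_ng$ lies in a fixed compact set and is $\equiv e_n\bmod\q$, and $q^{-O(1)}\le|\det g|\ll1$. Suppose that $g$ and $\gamma zg$ both satisfy these conditions, with $|z|\gg1$. Then $\xi zg$ and $e_ng$ are bounded, and congruent modulo $\q$. If $\nu=n$, it follows that $\xi^*h\in\varpi_\q\mathcal K$ for a fixed compact set $\mathcal K$. If $\nu=n-1$, we compare the first $n-1$ coordinates of $\xi zg\mathbf k^{-1}$ and $e_ng\mathbf k^{-1}=(0,a_n)$, and find $\xi^*h\in z^{-1}\varpi_\q\mathcal K$. In both cases there are at most $\cN(h,C/q)$ possibilities for $\xi^*$, counting $\xi^*=0$. This has two consequences.

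First, an off-diagonal term of \eqref{geom} with $|z|\ge1$ vanishes unless $\cN(h,C/q)>1$. Let $f_\infty$ and $f'_\infty$ be the restrictions of $f$ and $f'$ to the set where this inequality holds. For $|z|\le1$ we exchange the roles of $g$ and $\gamma zg$. The off-diagonal contribution is thus at most
\begin{equation}\label{off}
\big\|\cP|f_\infty|\big\|\,\big\|\cP|f'|\big\|+\big\|\cP|f|\big\|\,\big\|\cP|f'_\infty|\big\| .
\end{equation}

Second, for fixed $g$, the set of such pairs $(z,\gamma)$ with $|z|\asymp1$ has measure $\ll q^{\nu-n}\mathcal M(g,C/q)$. This is clear for $\nu=n$. For $\nu=n-1$, let $z$ vary in a coset of $\cO_\q^\times$. Given $\xi^*$, there are $O(|a_n|^{-1})$ choices for the last coordinate of $\xi$, because $|a_n|\ll1$. Given $\xi$, the congruence holds on at most a proportion $1/(q-1)$ of the coset.

Split $f$ into $O(\log q)$ pieces on which $|\det g|$ lies in a dyadic range. In the formula \eqref{geom} for the norm of one piece we have $|z|\asymp1$. By Cauchy--Schwarz and the second consequence,
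\[
\big\|\cP|f|\big\|^2\ll q^{\nu-n}\log q\int|f(g)|^2\mathcal M(g,C/q)\,dg\ll\mathcal Vq^{O(\eta)},
\]
where we used \eqref{Mmass}. For $f_\infty$, \eqref{grow} gives the extra factor $(R/q)^{1/[F:\Q]}$. Hence \eqref{off} is $\ll\mathcal Vq^{-1/(8n[F:\Q])+O(\eta)}$, which is acceptable for small $\eta$.

\subsection{The Spectral Side}
The function $W^\rho$ lies in the Bernstein component of $\tilde\rho$, so $\cP f$ is cuspidal. By Parseval's formula, $\langle\cP f,\cP f'\rangle$ is a constant times
\[
\sum_\pi\mathcal R(\pi)^{-1}\Big(\bigotimes_vQ_v\Big)(W_D^\sharp,W_{D'}^\sharp),
\]
where the $Q_v$ are now attached to $\pi$, with $j=n$. The sum runs over $\cF_\q$ and over the analogous forms which are unramified at $\q$.

Let $K_1\subset K_\q$ be the stabilizer of $e_n$ modulo $\q$. Only $K_1$-invariant vectors $W'$ contribute at $\q$. Against the truncation of $W_\lambda$, such a vector gives $\Vol(K_1)\,(\delta_B^{-1/2}W')(\varpi_\q^\lambda)$ if $\lambda_n=0$, and zero otherwise. For $\pi\in\cF_\q$ it is the newvector. By the formulae used in Lemma \ref{nonarch}(i), the term of $\pi$ is then $\mathcal V\,\ww(\pi)D(\pi)\overline{D'(\pi)}$, with $\ww(\pi)\geq0$ independent of $D$ and $D'$. The factors at $S$ are bounded by \eqref{fourier}, so that $\ww(\pi)\ll q^{-2n}\mathcal V^{-1}\mathcal R(\pi)^{-1}$, as required.

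If $\pi_\q$ is unramified, the $K_1$-invariant vectors form a space of dimension $n$. A unit vector satisfies $\sum_{\lambda_n=0}|(\delta_B^{-1/2}W')(\varpi_\q^\lambda)|^2q^{-|\lambda|}=1$. By Cauchy--Schwarz and \eqref{l2}, the term of $\pi$ is
\[
\ll\mathcal Vq^{-\nu}\cdot q^{\nu-1/2+O(\eta)}\,C(\pi)^{\eps}\,\mathcal R(\pi)^{-1}\prod_{v\in S}Q_v(W_v^\sharp).
\]
Here we bounded $\sum_\lambda|s_\lambda(\pi)|^2\N\lambda^{-1-\eps}$ by $L(1+\eps,\pi\times\tilde\pi)$, and used $|s_\mu|\le\N\mu^{O(1)}$ on $\prod_v\mathrm U(n)$. The sum over $\pi$ of the last three factors converges, and does not depend on $\q$. This follows from Bessel's inequality for the Poincar\'e series with $D=1$ and no condition at $\q$, and for its images under the centre of the enveloping algebra. So these forms contribute $O(\mathcal Vq^{-1/4})$. This proves Proposition \ref{orth}.\qed

\subsection{Typical Members of the Family}
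Taking $D=D'=1$ shows that $\ww$ has total mass $1+o(1)$. Put $\ell=\log q$ and $S_0=S\setminus\{v_0\}$.

\begin{lemma}\label{typical}
Let $\vartheta_0>0$. There is a compact set $\Omega_0$ of spherical unitary representations of $G(F_{S_0})$, all with exponents at most $\vartheta_0$, such that the following holds for large $q$. Outside a set of $\ww$-mass at most $1/4$, the members of $\cF_\q$ satisfy $\pi_{S_0}\in\Omega_0$ and $\mathcal R(\pi)\gg1$.
\end{lemma}
\begin{proof}
Take $D=D'=1$, and apply to $f$ a fixed spherical function $\varphi\in C_c^\infty(G(F_{S_0}))$. The proof of Proposition \ref{orth} is unaffected, since bounded right translations cost a constant in \eqref{fmass}. It shows that $\sum\ww(\pi)\widehat\varphi(\pi_{S_0})$ converges to the integral of $\widehat\varphi$ against the spectral measure of a unit vector in $L^2(Z'_{S_0}N\bs G(F_{S_0}),\bar\psi)$. That representation is tempered, since $Z'_{S_0}N$ is amenable. By the Stone--Weierstrass theorem, the $\widehat\varphi$ are dense in $C_0$ of the spherical unitary dual. So the law of $\pi_{S_0}$ converges weakly to a probability measure on the tempered dual. This gives $\Omega_0$, at the cost of mass $1/8$.

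Let $\pi_{S_0}\in\Omega_0$, and let $b(\fa)\ge0$ be the coefficients of $L(s,\pi\times\tilde\pi)$. By convexity there is $B$ such that $\sum_{X<\N\fa\le2X}b(\fa)\ll\mathcal R(\pi)X+q^{B/2}X^{1/2}$. Hence, for any fixed $B'$,
\begin{equation}\label{res}
\sum_{q^B<\N\fa\le q^{B'}}\frac{b(\fa)}{\N\fa}\ll\mathcal R(\pi)\ell+1 .
\end{equation}
Put $y=q^{\eta/4}$ and $b_v=|a_\pi(v)|^2$ for $v\notin S$, $q_v\le y^2$. The corresponding random variables $|\tr g_v|^2$ are independent and bounded, with mean one. We apply Proposition \ref{orth} with the inequalities of Markov and Chebyshev. For a large constant $C$, outside a set of mass $1/8$,
\begin{gather*}
\sum_{q_v\le y}\Big(\frac{b_v}{q_v}-\frac{b_v^2}{q_v^2}\Big)\ge\log\ell-C,\\
\sum_{q_v\le y}\frac{b_v\log q_v}{q_v}\le C\ell,\qquad\sum_{y<q_v\le y^2}\frac{b_v}{q_v}\ge\frac12 .
\end{gather*}
Weight the squarefree ideals $\fa_0$ composed of primes $v\notin S$ with $q_v\le y$ by $b(\fa_0)/\N\fa_0$. By the first inequality their total weight is $\gg\ell$. By the second, the mean of $\log\N\fa_0$ is at most $C\ell$, so half of the weight lies on $\N\fa_0\le q^{2C}$. Multiply $\fa_0$ by $m$ distinct primes with $y<q_v\le y^2$, where $m>4B/\eta$ is fixed. These products of primes have total weight $\gg1$, by the third inequality and the bound $b_v/q_v\ll y^{2\vartheta-1}$. So the left side of \eqref{res} is $\gg\ell$ for a suitable $B'$, and $\mathcal R(\pi)\gg1$.
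\end{proof}

\section{The Mollified Moments}

Let $(\sigma_i)$ be as in Theorem \ref{main}. From now on $S$ contains the ramified places of the $\sigma_i$, and the $\sigma_i$ are unramified at $v_0$. Let $\cC$ be a finite set of Hecke characters with $\chi^n=1$ and $\chi_v=1$ for all $v\in S$, such that the quotient of any two is ramified. Such sets can be arbitrarily large. Indeed, there are infinitely many characters of order dividing $n$, but only finitely many unramified ones, and finitely many possibilities for their components at $S$. The representations $\sigma_i\chi=\sigma_i\otimes\chi$, for all $i$ and all $\chi\in\cC$, are then separated.

For $V\in C_c^\infty(\R)$ and cuspidal $\sigma$, put
\begin{align*}
A_\sigma[V]&=\sum_\lambda\frac{s_\lambda(\alpha_\sigma)}{\N\lambda^{1/2}}V\Big(\frac{\log\N\lambda}\ell\Big)s_\lambda,\\
M_\sigma&=\sum_{\lambda:\ |\lambda_v|\le1}(-1)^{\sum|\lambda_v|}\frac{s_\lambda(\alpha_\sigma)}{\N\lambda^{1/2}}V_0\Big(\frac{\log\N\lambda}\ell\Big)s_\lambda .
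\end{align*}
Here $V_0$ is a fixed smooth function supported in $[-\eta_1,\eta_1]$, with $V_0(0)=1$. We consider polynomials
\begin{equation}\label{shape}
D=u\prod_iA_{\sigma_i'}[V_i]\,M_{\sigma_i''},
\end{equation}
where $\sigma_i'$ and $\sigma_i''$ are twists of $\sigma_i$ by members of $\cC$, each $V_i$ vanishes beyond $d_i/2+\eta/2$, and $u$ is a fixed monomial in the $\det g_v$. The product may also run over a subset of the indices. Each $A_{\sigma_i'}[V_i]$ is a sum of $O(\ell)$ blocks. The factor $u\prod M_{\sigma_i''}$ is a combination of $s_\mu$ with $\N\mu\ll q^{r\eta_1}$, whose coefficients have total size $q^{O(\eta_1)}$. So we can fix $\eta_1$, depending only on $n$ and $F$, such that Proposition \ref{orth} holds with error $O(q^{-\delta/2})$ for all $D,D'$ of the shape \eqref{shape}.

Put $\mathbf e(D)=\sum_i([\sigma_i']-[\sigma_i''])$, in the free abelian group which has the cuspidal representations as an orthonormal basis.

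\begin{lemma}\label{model}
Let $D,D'$ be of the shape \eqref{shape}, and let $q\to\infty$.
\begin{enumerate}
\item[(i)] We have $\E[D\overline{D'}]\ll\ell^{\langle\mathbf e(D),\mathbf e(D')\rangle}$.
\item[(ii)] If $\sigma_i'=\sigma_i''$ for all $i$, then $\E|D|^2\ll1$, uniformly in $S$ and $\cC$.
\item[(iii)] Let $D_\chi=\prod_iA_{\sigma_i\chi}[V_i]M_{\sigma_i\chi}$, with $V_i(0)=1$. For $\chi\ne\chi'$, both $\E[D_\chi]$ and $\E[D_\chi\overline{D_{\chi'}}]$ equal $1+O(\eps_S)+o(1)$. The $O$-constant is uniform in $S$ and $\cC$, and $\eps_S\to0$ as $S$ increases.
\end{enumerate}
\end{lemma}
\begin{proof}
Write each weight as $V(y)=\int\check V(t)e^{-(1+it)y}dt$, with $\check V$ a Schwartz function of integral $V(0)$. Take $u=1$ first. Then $D$ is an integral, against a Schwartz function of $t\in\R^{2r}$, of $\prod_vY_v$, where
\[
Y_v=\prod_i\frac{1-\tr(\alpha_{\sigma_i'',v})\tr(g_v)\,q_v^{-1/2-w_i/\ell}}{\det\big(1-\alpha_{\sigma_i',v}\otimes g_v\,q_v^{-1/2-z_i/\ell}\big)},
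\]
and the $z_i,w_i$ have real part $1$ and imaginary parts $t$. The product may be cut off at any sufficiently large point, which we send to infinity after taking expectations. Put
\[
x_v=\sum_i\frac{|a_{\sigma_i}(v)|}{q_v^{1/2}},\qquad\tilde x_v=x_v^2+\sum_i\sum_{k\ge2}\frac{|a_{\sigma_i}(v^k)|}{q_v^{k/2}} .
\]
Then $x_v\ll q_v^{\vartheta-1/2}$ and $\tilde x_v\ll1$. Rankin--Selberg theory gives $\sum_vx_v^2q_v^{-s}\log q_v\ll1/s$ for $s>0$. Together with \eqref{H}, this shows that $\sum_v\tilde x_v^2q_v^{s}$ converges for some $s>0$. Hence $\sum_v(x_v\tilde x_v+\tilde x_v^2)$ converges. We have $Y_v=1+y_v\tr g_v+O(\tilde x_v)$, where
\[
y_v=q_v^{-1/2}\sum_i\big(\tr(\alpha_{\sigma_i',v})q_v^{-z_i/\ell}-\tr(\alpha_{\sigma_i'',v})q_v^{-w_i/\ell}\big).
\]
On all our groups $\E\tr g_v=\E(\tr g_v)^2=0$ and $\E|\tr g_v|^2=1$, since $n\geq3$ in the case of $\mathrm{SU}(n)$. So the numerators change $\E Y_v$ only by $O(x_v\tilde x_v)$. Without them, Cauchy's identity shows that the expectation is $1$ on a unitary group. On $\mathrm{SU}(n)$ it is $\sum_{b\geq0}s_{(b^n)}(\alpha)q_v^{-bn/2}$, for a tuple $\alpha$ with $\mm(\alpha)\le\mm_v\le q_v^{d/4}$. The polynomial $s_{(b^n)}$ is a sum of at most $(b+1)^{d^2}$ monomials, of degree at most $b$ in each variable. So this expectation is $1+O(\mm_vq_v^{-n/2})$. In this case $d\le2n-3$, and $\sum_v\mm_vq_v^{-n/2}$ converges by Cauchy--Schwarz and Lemma \ref{mahler}.

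Let $\eps_S$ be the sum of all these errors over $v\notin S$. We have shown that
\begin{equation}\label{euler}
\prod_v\E[Y_v\overline{Y_v'}]=(1+O(\eps_S))\exp\Big(\sum_vy_v\overline{y_v'}\Big),
\end{equation}
uniformly in all parameters. The monomials $u$ alter a bounded number of factors, which remain bounded. So they do not affect (i), and as $|u|=1$ they do not affect (ii).

Integrating the Rankin--Selberg bound over $2/\ell\le s\le(2+T)/\ell$ gives
\[
\sum_vx_v^2q_v^{-2/\ell}\min\big(1,T\log q_v/\ell\big)\ll\log(2+T).
\]
So the exponent in \eqref{euler} differs from its value at $t=t'=0$ by $O(\log(2+\|t\|+\|t'\|))$, uniformly in $S$ and $\cC$. In case (ii) that value is zero, which proves (ii).

Let $\sigma,\sigma'$ be two of our representations, and fix $z$ with $\Re z=2$. By \eqref{H} and the behaviour of $L(s,\sigma\times\tilde\sigma')$ at $s=1$,
\[
\sum_v\tr(\alpha_{\sigma,v})\overline{\tr(\alpha_{\sigma',v})}\,q_v^{-1-z/\ell}=\mathbf 1_{\sigma\simeq\sigma'}\log(\ell/z)+c_{\sigma,\sigma'}+o(1).
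\]
Thus the exponent at $t=t'=0$ is $\langle\mathbf e(D),\mathbf e(D')\rangle\log\ell+O(1)$, which proves (i). In case (iii) no logarithms occur and the constants cancel, so the exponent tends to zero for all fixed $t,t'$. Dominated convergence proves (iii).
\end{proof}

\section{Conclusion of the Proof of the Main Theorem}

Choose $\vartheta_0$ with $\vartheta+\vartheta_0<1/2$, and let $\cF_\q^\circ$ be the set of $\pi\in\cF_\q$ which satisfy the conclusion of Lemma \ref{typical}. Let $\pi\in\cF_\q^\circ$ and $\chi\in\cC$. The function $\mathcal L(s)=L^\flat(\frac12+s,\sigma_i\chi\times\pi)$ is entire, and
\[
\mathcal L(-s)=\epsilon_{i,\chi}(\pi)\,q^{d_is}\,\Gamma_\pi(s)\,\overline{\mathcal L(\bar s)},\qquad|\epsilon_{i,\chi}(\pi)|=\Gamma_\pi(0)=1 .
\]
The factor $\Gamma_\pi$ comes from $S$ and from the conductor $\mathfrak f_\chi$ of $\chi$. By the choice of $\vartheta_0$, and since the $L$-factor at $v_0$ is $1$, it is holomorphic in a fixed half-plane containing $\Re s\geq 0$. It has polynomial growth in vertical strips, uniformly in $\pi$.

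The local root numbers at $S$ do not depend on $\chi$. The one at $\q$ depends on $\chi$ through $\chi(\varpi_\q)^{d_i}$. At the primes dividing $\mathfrak f_\chi$, both $\pi$ and $\sigma_i$ are unramified. So the root numbers there depend on $\pi$ only through $u_\chi(\pi)^{d_i}$, where $u_\chi=\prod_v(\det g_v)^{\ord_v\mathfrak f_\chi}$. Therefore
\begin{equation}\label{root}
\epsilon_{i,\chi}(\pi)=\epsilon_i(\pi)\,c_{i,\chi}\,u_\chi(\pi)^{d_i},
\end{equation}
where $\epsilon_i(\pi)$ is independent of $\chi$, $c_{i,\chi}$ is independent of $\pi$, and both have modulus one.

Fix a smooth real function $V_i$, equal to $1$ for $y\le d_i/2-\eta/4$, with $V_i(y)+V_i(d_i-y)=1$. Put $A_{i,\chi}=A_{\sigma_i\chi}[V_i]$, which involves only the values at $y\geq0$, and put $M_{i,\chi}=M_{\sigma_i\chi}$. The transform $\widehat V_i(z)=-z^{-1}\int V_i'(y)e^{zy}dy$ has residue $1$ at $z=0$, and satisfies $\widehat V_i(-z)=-e^{-d_iz}\widehat V_i(z)$. Shifting the contour in $A_{i,\chi}(\pi)=\int_{(\ell)}\widehat V_i(z)\mathcal L(z/\ell)\frac{dz}{2\pi i}$ to the left gives
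\[
\mathcal L(0)=A_{i,\chi}(\pi)+\epsilon_{i,\chi}(\pi)\int_{(\ell)}\widehat V_i(z)\,\Gamma_\pi(z/\ell)\,\overline{\mathcal L(\bar z/\ell)}\,\frac{dz}{2\pi i}.
\]
Let $V^\sharp\in C_c^\infty(\R)$ be real, equal to $1$ on $[0,d_i/2+\eta/3]$, and zero beyond $d_i/2+\eta/2$. Moving the contour far to the right shows that we may insert $V^\sharp(\log\N\lambda/\ell)$ in the last Dirichlet series, at the cost of $O(q^{-B})$. We then move to $\Re z=1$, where $\Gamma_\pi(z/\ell)=1+O(|z|^{O(1)}/\ell)$. This gives
\begin{multline*}
\mathcal L(0)=A_{i,\chi}(\pi)+\epsilon_{i,\chi}(\pi)\overline{A_{i,\chi}(\pi)}\\
+O\Big(q^{-B}+\frac1\ell\int_{(1)}\big|A_{\sigma_i\chi}[V^\sharp e^{-z\,\cdot}](\pi)\big|\frac{|dz|}{|z|^B}\Big).
\end{multline*}
Multiply by $M_{i,\chi}(\pi)$. By Proposition \ref{orth} and Lemma \ref{model}(ii), applied to a single factor, the main terms are then bounded in $L^2(\ww)$, and the error has norm $O(1/\ell)$.

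Take the product over $i$, average over $\chi$, and use \eqref{root}. For all $\pi\in\cF_\q^\circ$ outside a set of mass $o(1)$, we obtain
\begin{equation}\label{avg}
\frac1{|\cC|}\sum_{\chi\in\cC}\prod_iL^\flat(\tfrac12,\sigma_i\chi\times\pi)M_{i,\chi}(\pi)=\sum_{J\subset\{1,\dots,r\}}\mathcal S_J(\pi)\prod_{i\in J}\epsilon_i(\pi)+o(1),
\end{equation}
where
\[
\mathcal S_J=\frac1{|\cC|}\sum_{\chi\in\cC}u_\chi^{d_J}\prod_{i\notin J}A_{i,\chi}\prod_{i\in J}c_{i,\chi}\overline{A_{i,\chi}}\,\prod_iM_{i,\chi}.
\]
The unknown root numbers $\epsilon_i(\pi)$ do not occur in $\mathcal S_J$, which is defined on all of $\cF_\q$. Up to a constant of modulus one, the term $(\chi,\chi')$ of $|\cC|^2|\mathcal S_J|^2$ is $D_{\chi,\chi'}\overline{D_{\chi',\chi}}$, where
\[
D_{\chi,\chi'}=u_\chi^{d_J}\prod_{i\notin J}A_{i,\chi}\prod_{i\in J}A_{i,\chi'}\prod_iM_{i,\chi}.
\]
This has the shape \eqref{shape}, so Proposition \ref{orth} and Lemma \ref{model} apply. The terms with $\chi=\chi'$ have mean $O(1)$, uniformly in $S$ and $\cC$ as $q\to\infty$. If $\chi\neq\chi'$ and $J\ne\emptyset$, then
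\[
\mathbf e(D_{\chi,\chi'})=-\mathbf e(D_{\chi',\chi})=\sum_{i\in J}\big([\sigma_i\chi']-[\sigma_i\chi]\big),
\]
so the mean is $O(\ell^{-2|J|})$. For $J=\emptyset$ we use Lemma \ref{model}(iii). Altogether
\[
\limsup_{q\to\infty}\sum_{\pi\in\cF_\q}\ww(\pi)\big|\mathcal S_J(\pi)-\mathbf 1_{J=\emptyset}\big|^2\ll\frac1{|\cC|}+\eps_S,
\]
with a constant independent of $S$ and $\cC$.

Now fix first $S$ and then $\cC$ sufficiently large. By Chebyshev's inequality, for large $q$ the right side of \eqref{avg} is within $1/2$ of $1$ on a subset of $\cF_\q^\circ$ of mass at least $1/2$. On $\cF_\q^\circ$ we have $\ww(\pi)\ll q^{-\nu}$, so this subset has $\gg q^\nu$ elements. For each such $\pi$, some term on the left of \eqref{avg} is non-zero. Since Euler factors never vanish, there is $\chi\in\cC$ with
\[
\prod_iL\big(1/2,(\pi\otimes\chi)\times\sigma_i\big)\ne0 .
\]
The twist $\pi\otimes\chi$ has the same central character and the same Archimedean component as $\pi$. Its conductor divides $\mathfrak n\q$, where $\mathfrak n$ is the conductor of $\rho$ times $\prod_{\chi\in\cC}\mathfrak f_\chi^n$. Each representation arises from at most $|\cC|$ pairs $(\pi,\chi)$. Theorem \ref{main} follows, with $\Omega$ the projection of $\Omega_0$ to the Archimedean places.\qed

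\end{document}
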